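\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Combs and complex structures on two-sphere bundles}
\author{Claude}
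\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Yau's conjecture on the existence of complex structures for a class of six-manifolds realizing every finitely presented fundamental group. The twistor space of any closed oriented four-manifold $N$ admits a complex structure after a single fiber is blown up. If the universal cover of $N$ is not spin, then infinitely many $S^2$-bundles over $N$ itself admit complex structures. These include $N\times S^2$ whenever $H_4(\pi_1(N),\ZZ)=0$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Our construction begins with the twistor space $Z(N)$ of a closed connected oriented four-manifold $N$. This is an $S^2$-bundle over $N$ with a natural homotopy class of almost complex structures. The structure defined by a metric is integrable exactly when the metric is anti-self-dual \cite{AHS}. Taubes \cite{Taubes} proved that $N\#k\overline{\PP}{}^2$ has such a metric for all large $k$. This gives complex threefolds with any finitely presented fundamental group, but it gives no control over $k$, and hence none over the diffeomorphism type.

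According to a conjecture of Yau \cite{Yau}, a closed almost complex manifold of dimension at least six should always carry a complex structure. Alp\"oge--Claude \cite{AC} settled the case of $S^6$; see \cite{Engel}. Viaclovsky then found many more complex six-spheres, using combs in \cite{Combs} and Hopf transformations in \cite{K3}. Complex structures have also been constructed on $S^2\times S^4$ \cite{LLZ,GFL} and on $T^2\times S^4$ \cite{GTY}. In these works one builds a particular threefold and then recognizes it.

Here we prescribe the smooth manifold first. We use combs to find holomorphic curves in prescribed homotopy classes on one of Taubes's threefolds, and we remove the unwanted topology by surgery along these curves. The first result needs no stabilization of the four-manifold.

\begin{theorem}\label{t:bundles}
Let $p:M\to N$ be an oriented $S^2$-bundle over a closed connected oriented four-manifold, and write $w_2(M)=p^*w$. Suppose that $w$ is Poincar\'e dual to a spherical class and is nonzero on some spherical class. Then $M$ admits a complex structure. In particular:
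\begin{enumerate}[label=\textup{(\roman*)}]
\item If the universal cover of $N$ is not spin, then infinitely many $S^2$-bundles over $N$ have complex total space.
\item If, in addition, $H_4(\pi_1(N),\ZZ)=0$, then $N\times S^2$ admits a complex structure.
\item If $N$ is spin, then $(N\#\PP^2)\times S^2$ admits a complex structure.
\end{enumerate}
\end{theorem}

The condition in (ii) holds for cyclic groups, free groups, surface groups, and fundamental groups of orientable three-manifolds. There is no restriction on the fundamental group in (i) or (iii), and $N$ need not be almost complex. For the twistor space itself, one blow-up can replace Taubes's $k$ connected sums.

\begin{theorem}\label{t:twistor}
For every closed connected oriented four-manifold $N$, the natural almost complex structure on the blow-up of $Z(N)$ along one fiber is homotopic to an integrable one. Furthermore, $Z(N)\#Y$ admits a complex structure for every closed simply connected non-spin six-manifold $Y$ with torsion-free homology.
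\end{theorem}

Both theorems follow from the next one. The fiber sum $\#_\ell$ and the surgeries in its statement are recalled in Subsection~\ref{smoothsurgery}.

\begin{theorem}\label{t:main}
Let $N$ be a closed connected oriented four-manifold. Let $Y$ be a closed simply connected almost complex six-manifold with torsion-free homology and primitive first Chern class, and let $\ell\subset Y$ be an embedded two-sphere with $c_1\cdot\ell=4$. Let $M$ be obtained from $Z(N)\#_\ell Y$ by surgery on finitely many disjoint two-spheres on which $c_1$ vanishes. Then the almost complex structure of $M$ is homotopic to an integrable one.
\end{theorem}

We do not prove Yau's conjecture for all six-manifolds. In particular, we need a sphere on which $c_1=1$, so the method does not apply to $Z(N)$ before the blow-up. Earlier studies of complex structures on sphere bundles over four-manifolds include \cite{LeBrun,Deschamps}. There the fibers are holomorphic curves, which we do not require.

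The holomorphic surgeries we use are known. Conifold transitions are due to Clemens and Friedman \cite{Clemens,Friedman}, and sums along lines to Kato and Donaldson--Friedman \cite{Kato,DF}. Hopf transformations are due to Tsuji \cite{Tsuji} and, in the generality needed here, to Viaclovsky \cite{K3}. Comb smoothing is classical \cite{Kollar,GHS}. The idea of attaching teeth to a handle which is not holomorphic is Gournay's \cite{Gournay}, following Taubes and Donaldson \cite{Donaldson}; see \cite{HW} for recent results of this kind on projective varieties. We prove the version that we need. What is new is a way of combining these operations which reaches a prescribed diffeomorphism type exactly.

\subsection{Outline}
Section~\ref{topology} contains the topological preliminaries, and Section~\ref{surgeries} describes the holomorphic surgeries. In Section~\ref{combs}, we turn a smooth surface into a holomorphic curve by attaching many lines. In Section~\ref{unobstructed}, we modify Taubes's twistor space so that $H^2(\Theta)=0$, where $\Theta$ is the tangent sheaf. After this, all conifold transitions can be carried out.

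One cannot expect smoothing alone to finish the proof. The number
\begin{align*}
\chi(\Theta)=\tfrac12c_1^3-\tfrac{19}{24}c_1c_2+\tfrac12c_3
\end{align*}
can be arbitrarily large for the manifolds in Theorem~\ref{t:main}, whereas $H^2(\Theta)=0$ forces $\chi(\Theta)\leq h^0(\Theta)$. In Section~\ref{proof}, we therefore correct the characteristic classes after all smoothings have been made. The key point is that a \emph{fixed} number of blow-ups, along rational curves of \emph{variable} degree, can correct an error of any size. The homology added by these blow-ups is then removed by Hopf transformations. These involve no deformation, and their centers can be chosen before the error is known.

Theorems~\ref{t:bundles} and~\ref{t:twistor} are proved in Section~\ref{applications}, and Section~\ref{questions} lists some cases which remain open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Topological preliminaries}\label{topology}

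\subsection{Smooth surgeries}\label{smoothsurgery}
Homology has integer coefficients unless stated otherwise. The map $SO(6)/U(3)=\PP^3\to\PP^\infty$ is $7$-connected. Thus homotopy classes of almost complex structures on an oriented six-manifold correspond bijectively to spin$^c$ structures, and we identify the two. When $H^2$ is torsion-free, they correspond to the integral lifts $c_1$ of $w_2$.

By general position, homotopic embeddings of a closed surface, connected or not, in a six-manifold are isotopic. An embedded two-sphere on which $c_1$ is even has a neighborhood $S^2\times D^4$. The framing is unique up to homotopy, since $\pi_2(SO(4))=0$.

If $c_1$ vanishes on the sphere, \emph{surgery} replaces this neighborhood by $D^3\times S^3$. If $M$ and $Y$ each contain a sphere $\ell$ with $c_1\cdot\ell=4$, the \emph{fiber sum} $M\#_\ell Y$ is formed by removing both neighborhoods and identifying the boundaries, using a reflection of $S^3$. In $Z(N)$ we always take $\ell$ to be a fiber. In both operations the spin$^c$ structure extends uniquely to the new manifold, and it extends over the natural cobordism. In particular, the Todd genus $\Td$ is invariant under surgery and additive under fiber sums.

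We use the following classification theorem \cite{Wall,Jupp,Zhubr}.

\begin{theorem}\label{wall}
Let $Y,Y'$ be closed simply connected oriented smooth six-manifolds with torsion-free homology. Then $Y$ is the connected sum of a manifold with $b_3=0$ and copies of $S^3\times S^3$. If $b_3(Y)=b_3(Y')$, every isomorphism $H_2(Y')\to H_2(Y)$ which matches the cubic forms, $p_1$, and $w_2$ is induced by an orientation-preserving diffeomorphism.
\end{theorem}

\subsection{The index polynomial}
Let $A$ be a finitely generated free abelian group with a surjection $c:A\to\ZZ$, and put $A^*=\Hom(A,\ZZ)$. A \emph{marking} of a closed almost complex six-manifold $Y$ is a homomorphism $h:H_2(Y)\to A$ with $c\circ h=c_1$. Its \emph{index polynomial} is
\begin{align}\label{index}
P_{Y,h}(x)=\int_Y\Bigl(\tfrac16\bigl(h^*x+\tfrac12c_1\bigr)^3-\tfrac1{24}\,p_1\bigl(h^*x+\tfrac12c_1\bigr)\Bigr),\qquad x\in A^*.
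\end{align}
It is integer-valued by the index theorem, and it satisfies $P_{Y,h}(0)=\Td(Y)$ and
\begin{align}\label{serre}
P(-c-x)=-P(x).
\end{align}
If $h$ is an isomorphism, $P_{Y,h}$ determines the cubic form and $p_1$.

Let $\cP$ be the finitely generated group of integer-valued polynomials of degree at most three on $A^*$ which satisfy \eqref{serre} and vanish at $0$. For $\beta,\psi\in A$ with $c(\psi)=1$, define
\begin{align}\label{G}
G(\beta,\psi)(x)=c(\beta)\binom{x(\psi)+1}{3}-x(\beta)\binom{x(\psi)+1}{2}.
\end{align}
This is linear in $\beta$, and direct substitution shows that it belongs to $\cP$.

Suppose that $Y$ is complex near a smooth rational curve $C$, and let $\widetilde Y$ be the blow-up along $C$. Then $H_2(\widetilde Y)=H_2(Y)\oplus\ZZ f$, where $f$ is a fiber of the exceptional divisor and the first summand has intersection number zero with that divisor. If $h$ is a marking of $\widetilde Y$ and $\psi=h(f)$, then
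\begin{align}\label{blowindex}
P_{\widetilde Y,h}=P_{Y,h}+G\bigl(h(C)+\psi,\psi\bigr).
\end{align}
Indeed, the difference is local near $C$, so it can be computed by Riemann--Roch in a projective model. For $m=x(\psi)\geq0$ and $d=x(h(C))$, it equals $-\sum_{k=0}^{m-1}\chi(S^k\cN_C^*(d))$, where $\cN_C$ is the normal bundle. Since $\deg\cN_C=c(h(C))-2$, summation gives \eqref{blowindex}.

\begin{lemma}\label{generate}
The group $\cP$ is generated by the polynomials $G(\beta,\psi)$ with $c(\beta)=c(\psi)=1$.
\end{lemma}

\begin{proof}
Let $\cP'$ be the subgroup they generate. By linearity it contains $G(\beta,\psi)$ for every $\beta\in A$. Write $A=\ZZ\phi\oplus A_0$, where $c(\phi)=1$ and $A_0=\ker c$. Put $m=x(\phi)$, and regard the elements of $A_0$ as linear functions of $x$.

We first restrict to the hyperplane $m=0$. For $y,z\in A_0$, the polynomials $G(\phi,\phi+y)$ and $-G(z,\phi+y)$ restrict to $\binom{y+1}3$ and $z\binom{y+1}2$. From these we obtain
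\begin{align*}
\binom{y+1}2=y\binom{y+1}2-3\binom{y+1}3.
\end{align*}
Replacing $y$ by $-y$ gives $\binom y2$ and $z\binom y2$. Differences then give $y$, $zy$, and $\binom y3$, and polarization gives $zyy'$. Thus the restrictions of $\cP'$ include all integer-valued polynomials of degree at most three which vanish at the origin.

It remains to consider $P\in\cP$ vanishing on $m=0$. By \eqref{serre}, it also vanishes on $m=-1$, and
\begin{align*}
P=m(m+1)\bigl(a(2m+1)+z\bigr),\qquad a\in\mathbb Q,\quad z\in A_0\otimes\mathbb Q.
\end{align*}
Integrality at $m=1$ gives $6a\in\ZZ$ and $2z\in A_0$. Hence $P=-6a\,G(\phi,\phi)-G(2z,\phi)$ belongs to $\cP'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Holomorphic surgeries}\label{surgeries}

A \emph{line} in a complex threefold is a smooth rational curve with normal bundle $\cO(1)^{\oplus2}$. A \emph{$(-1,-1)$-curve} is one with normal bundle $\cO(-1)^{\oplus2}$. The small deformations of a line which pass through a given point of it form a two-parameter family. Their tangent directions at that point fill an open set, and they foliate an open set away from the point. A general member therefore meets a given complex curve or smooth real surface in no other point.

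We often use Kodaira's theorem \cite{Kodaira}: a compact submanifold whose normal bundle has vanishing $H^1$ persists under small deformations.

\subsection{Blow-ups}
For the blow-up $b:\widetilde X\to X$ along a smooth curve $L$, the higher direct images of $\Theta_{\widetilde X}$ vanish, and $b_*\Theta_{\widetilde X}$ is the kernel of $\Theta_X\to\cN_L$. Hence
\begin{align}\label{H2}
H^2(\widetilde X,\Theta_{\widetilde X})\simeq H^2(X,\Theta_X)\qquad\text{if }H^1(\cN_L)=0.
\end{align}
If $L$ is a line, the exceptional divisor is $\PP^1\times\PP^1$ with normal bundle $\cO(1,-1)$. This bundle has no cohomology.

Suppose that a smooth curve $C$ meets $L$ at one point $x$, with distinct tangents. The normal sheaf of the strict transform of $C$ consists of the sections of $\cN_C$ whose value at $x$ lies in the direction of $L$. We call this the \emph{modification} of $\cN_C$ at the corresponding point of $\PP(\cN_C)$.

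\begin{lemma}\label{modify}
Let $\mathcal V$ be a rank-two bundle on a smooth compact connected curve, with $H^1(\mathcal V)=0$, and put $m=\chi(\mathcal V)$. Choose successively a general point in each of $m$ nonempty open subsets of $\PP(\mathcal V)$. Then the modification at these points has $H^0=H^1=0$.
\end{lemma}

\begin{proof}
A nonzero section does not point in a general direction at a general point. Thus each modification lowers both $h^0$ and $\chi$ by one.
\end{proof}

For a curve $C$ in a threefold, $\chi(\cN_C)=c_1\cdot C$. A rank-two bundle with no cohomology on $\PP^1$ is $\cO(-1)^{\oplus2}$. On an elliptic curve, all indecomposable summands of such a bundle have degree zero, so the bundle is flat by Weil's theorem \cite{Atiyah}.

\subsection{Smoothings}
Let $C$ be a $(-1,-1)$-curve in a compact threefold $X$. Since $K_X|_C$ is trivial, restriction to $C$ gives a functional
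\begin{align}\label{functional}
H^1(X,\Omega^1_X\otimes K_X)\longrightarrow H^1(C,K_C\otimes K_X)\simeq\CC.
\end{align}
By Serre duality, this is an element $o(C)\in H^2(X,\Theta_X)$, defined up to scale.

Let $C_1,\dots,C_n$ be $(-1,-1)$-curves and let $\ell_1,\ell_1',\dots,\ell_r,\ell_r'$ be lines, all pairwise disjoint. Contract each $C_i$ to a node. Blow up the lines, and identify the exceptional divisors over $\ell_j$ and $\ell_j'$ by an isomorphism exchanging the rulings. Denote the resulting space by $X_*$ and its double surfaces by $Q_j$.

\begin{proposition}\label{smoothing}
Suppose that the classes $o(C_i)$ span $H^2(X,\Theta_X)$, and still do so when any one is omitted. Then $X_*$ has a one-parameter smoothing $X_t$ with smooth total space. For small $t\ne0$,
\begin{align*}
H^2(X_t,\Theta_{X_t})=0,\qquad \Td(X_t)=\Td(X)-r.
\end{align*}
\end{proposition}

\begin{proof}
We combine the calculations of \cite[Section~4]{Friedman} and \cite[Section~5]{DF}. Put $\cT^i=\mathcal Ext^i(\Omega^1_{X_*},\cO_{X_*})$. The two normal bundles of $Q_j$ are dual, so
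\begin{align*}
\cT^1=\CC^n\oplus\bigoplus_j\cO_{Q_j},\qquad H^1(\cT^1)=0,\qquad \cT^2=0.
\end{align*}
Near $Q_j$, the sheaf $\cT^0$ consists of the vector fields on the normalization which are tangent to both copies of $Q_j$ and agree there. Near a node, it is the direct image of $\Theta_X$, and the higher direct images vanish. The cohomology of $\cO(1,-1)$ and the higher cohomology of $\Theta_{Q_j}$ vanish. Therefore \eqref{H2} gives $H^2(\cT^0)\simeq H^2(X,\Theta_X)$, and we have an exact sequence
\begin{align*}
\Ext^1(\Omega^1_{X_*},\cO)\longrightarrow\CC^n\oplus\CC^r\xrightarrow{\ d\ }H^2(X,\Theta_X)\longrightarrow\Ext^2(\Omega^1_{X_*},\cO)\longrightarrow0.
\end{align*}

The summand belonging to $C_i$ is the local cohomology group $H^2_{C_i}(\Theta_X)$, and $d$ is the natural map on this summand \cite{Friedman}. Under $\Theta_X=\Omega^2_X\otimes K_X^{-1}$, the summand is spanned by the fundamental class of $C_i$. Its image is thus spanned by $o(C_i)$.

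By hypothesis, $d$ is surjective and its kernel contains a vector with all coordinates nonzero. Hence $\Ext^2=0$, deformations are unobstructed, and this vector gives the required smoothing. The vanishing on $X_t$ follows from semicontinuity of $\Ext^2$. Finally, $\chi(\cO_{X_t})=\chi(\cO_{X_*})=\chi(\cO_X)-r$.
\end{proof}

The hypothesis is automatic if $H^2(X,\Theta_X)=0$. As a smooth manifold, $X_t$ is obtained from $X$ by surgery on each $C_i$ and a \emph{self-sum} along each pair $\ell_j,\ell_j'$. The self-sum removes tubular neighborhoods of the two lines and identifies their boundaries \cite{Clemens,DF}.

\subsection{Hopf transformations}
The following is \cite[Theorem~4.2]{K3}.

\begin{theorem}\label{hopf}
Let $\Gamma$ be a smooth elliptic curve with flat holomorphic normal bundle in a compact complex threefold $X$, and let $\lambda\in\pi_1(\Gamma)$ be primitive. There is a compact complex threefold $X'$ containing a smooth divisor $H$, which is a Hopf surface diffeomorphic to $S^1\times S^3$, such that $X'\setminus H\simeq X\setminus\Gamma$. A meridian of $H$ is homotopic in $X$ to $\lambda$.
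\end{theorem}

The last assertion is read off from the construction in \cite[Subsection~4.1]{K3}. One writes $\Gamma=\CC^*_t/\rho^{\ZZ}$, with $\lambda$ the unit circle, and adds $H$ at $t=0$.

\subsection{The effect on homology}
Call a closed connected oriented six-manifold \emph{tame} if $\pi_1$ is free, $H_2$ is torsion-free, and $b_3=0$. In the next lemma, a complex structure is needed only near the centers.

\begin{lemma}\label{homology}
Let $Y$ be tame and almost complex. Each operation below gives a tame manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Blowing up a smooth rational curve preserves $\pi_1$ and adds a summand $\ZZ f$ to $H_2$.
\item Surgery on a sphere with primitive homology class preserves $\pi_1$ and divides $H_2$ by that class.
\item A self-sum along lines $\ell,\ell'$ with $\ell-\ell'$ primitive adds a free generator to $\pi_1$ and divides $H_2$ by $\ell-\ell'$.
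\item Let $\Gamma_1,\dots,\Gamma_r$ be disjoint elliptic curves with flat normal bundles, whose classes are part of a basis of $H_2$. Suppose that the loops $\lambda_j\subset\Gamma_j$ are conjugate to the members of a free basis of $\pi_1$. Then the Hopf transformations kill $\pi_1$ and divide $H_2$ by the classes $\Gamma_j$. They preserve the index polynomial of any marking which vanishes on these classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing a real surface changes neither $\pi_1$ nor $H_2$. The claims about these groups in (i)--(iii) follow from van Kampen and Mayer--Vietoris. The sign in (iii) is forced by $c_1\cdot\ell=c_1\cdot\ell'$.

In (iv), let $Y'$ be the new manifold, $H$ the union of the Hopf surfaces, and $Y^-=Y'\setminus H$. The meridians normally generate $\pi_1(Y^-)$, so $Y'$ is simply connected. The Thom isomorphism gives an exact sequence
\begin{align*}
H_1(H)\longrightarrow H_2(Y^-)\longrightarrow H_2(Y')\longrightarrow H_0(H)\longrightarrow H_1(Y^-).
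\end{align*}
The last map is injective. Each end of $Y^-$ has the homotopy type of $T^2\times S^3$. Its second homology is generated by a push-off of $\Gamma_j$, and this is the image of the corresponding generator of $H_1(H)$. This computes $H_2(Y')$. A class $h^*x$ vanishing on the $\Gamma_j$ is represented by a closed form with compact support in $Y^-$. The same holds for $c_1=h^*c$. Hence the integral \eqref{index} is unchanged.

The four operations change the Euler characteristic by $2,-2,-4,0$, respectively. The identity $\chi=2-2b_1+2b_2-b_3$ then gives $b_3=0$ in each case.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Combs with a smooth handle}\label{combs}

\begin{definition}
A \emph{supply of lines} in a complex threefold $V$, not necessarily compact, is a pair $(U,\cL)$. Here $\cL$ is an open set of lines in the Douady space, and $U\subset V$ is a connected open set contained in their union. A smooth map $u:B\to V$ from a compact connected Riemann surface is \emph{admissible} if $u^{-1}(U)$ is nonempty and contains $\supp\db u$.
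\end{definition}

Two admissible maps have an admissible connected sum along any path in $U$ joining them. Removing a compact curve from $U$, and discarding the lines which meet it, leaves a supply of lines.

\begin{proposition}\label{comb}
Let $u:B\to V$ be admissible. Let $B_0$ be a nonempty open set with
\begin{align*}
\supp\db u\subset B_0\Subset u^{-1}(U),\qquad \overline{B_0}\neq B.
\end{align*}
There is a holomorphic embedding $B\to V$, with image $C$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item It is as close as desired to $u$ on $B\setminus B_0$, and it maps $B_0$ into the union of the lines of $\cL$.
\item It is homotopic to $u$ with $n$ lines of $\cL$ attached, where $n$ exceeds any number given in advance.
\item The curve $C$ misses any given compact curve, and $H^1(\cN_C(-p-q))=0$ for all $p,q\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix distinct points $p_1,\dots,p_k\in B\setminus\overline{B_0}$, with $k\geq4$ large.

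\smallskip
\noindent\emph{Step 1: an equation solved by $u$.}
Every point of $U$ has a neighborhood $O$ with holomorphic maps $\Phi:\PP^1\times O\to V$ such that $\Phi(0,y)=y$ and $\Phi(\cdot,y)$ parametrizes a line of $\cL$. We can choose three of these so that the vector fields $\xi=\partial_w\Phi(0,\cdot)$ form a frame, where $w$ is the coordinate on $\PP^1$.

Cover $\supp\db u$ by a nonempty finite collection of coordinate disks $D_\nu\Subset B_0$, with coordinates $z_\nu$, such that each $u(\overline{D_\nu})$ lies in such a neighborhood. List each disk three times, once for each pair $(\Phi_\nu,\xi_\nu)$. For $a=(a_\nu)$ with $a_\nu\in C_c^\infty(D_\nu)$, consider the equation
\begin{align}\label{limit}
\db v=\sum_\nu a_\nu\,\xi_\nu(v)\,d\bar z_\nu .
\end{align}
A partition of unity gives $a^0$ such that $(u,a^0)$ is a solution.

Write nearby maps as $v(z)=e_z(\eta(z))$, where $\eta$ is a section of $u^*\Theta_V$ and $e_z$ is a holomorphic chart centered at $u(z)$, depending smoothly on $z$. Such charts are obtained by averaging local coordinate maps with a partition of unity on $B$. In terms of $\zeta=(\eta,a-a^0)$, equation \eqref{limit} becomes
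\begin{align*}
\db_0\eta+g(\zeta)=0.
\end{align*}
Here $\db_0$ is a fixed Cauchy--Riemann operator, and $g$ has order zero, is holomorphic in $\zeta$, and satisfies $g(0)=0$.

The linear map
\begin{align*}
\zeta\longmapsto\bigl(\db_0\eta+g'(0)\zeta,\ \eta(p_1),\dots,\eta(p_k)\bigr)\in L^4\oplus\CC^{3k},\qquad \eta\in W^{1,4},
\end{align*}
is surjective. Indeed, the first component of an annihilator of its image is holomorphic away from the $p_i$, for the dual Cauchy--Riemann operator. It vanishes on the $D_\nu$, hence everywhere, and then the remaining components vanish too. The operator in $\eta$ is Fredholm, so we keep surjectivity after restricting $a-a^0$ to a finite-dimensional space $\mathcal A$. Let $R$ be a bounded right inverse. It is compact as a map into $C^{1/4}\oplus\mathcal A$.

\smallskip
\noindent\emph{Step 2: attaching the teeth.}
Take a square grid of mesh $\delta$ in each coordinate $z_\nu$, and consider the squares meeting the support of some $a_\nu$ with $a\in a^0+\mathcal A$. Each is within distance $O(\delta)$ of only boundedly many others, from all the grids. We can therefore choose one point $z_j$ in each square so that the coordinate disks of radius $\kappa\delta$ about these points are disjoint, with $\kappa>0$ independent of $\delta$.

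Let $\chi_j$ be a rescaled cutoff function supported in the $j$-th disk and equal to one on the disk of half the radius. If this disk belongs to the grid with index $\nu$, write $z=z_\nu$ and set
\begin{align*}
\epsilon_j=\frac{\delta^2a_\nu(z_j)}{\pi},\qquad
w_j(z)=\frac{\chi_j(z)\,\epsilon_j}{z-z_j},\qquad
\widehat v(z)=\Phi_\nu\bigl(w_j(z),v(z)\bigr).
\end{align*}
Outside the disks put $\widehat v=v$. Up to homotopy, $\widehat v$ is $v$ with one line attached for each nonzero $\epsilon_j$.

The functions $\theta_j=-\epsilon_j(z-z_j)^{-1}\partial_{\bar z}\chi_j$ are bounded uniformly in $\delta$, and their integrals are $\pi\epsilon_j=\delta^2a_\nu(z_j)$. Hence their sum over the grid with index $\nu$ converges weakly to $a_\nu$ as $\delta\to0$. On $\supp\theta_j$ we have $w_j=O(\delta)$, so $\partial_y\Phi_\nu$ is invertible there. By the chain rule, $\widehat v$ is holomorphic provided that
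\begin{align}\label{discrete}
\db v=\sum_j\theta_j\,\bigl((\partial_y\Phi_\nu)^{-1}\partial_w\Phi_\nu\bigr)(w_j,v)\,d\bar z_\nu.
\end{align}
The vector multiplying $\theta_j$ is $\xi_\nu(v)+O(\delta)$.

Write \eqref{discrete} as $\db_0\eta+g_\delta(\zeta)=0$. On a small ball in $C^{1/4}\oplus\mathcal A$, the differences $g_\delta(\zeta)-g(\zeta)$ are bounded in $L^\infty$. They tend weakly to zero uniformly in $\zeta$, since the ball is precompact in $C^0\oplus\mathcal A$. As $R$ is compact, the holomorphic maps
\begin{align*}
\Psi_{\delta,\tau}(\zeta)=R\bigl(g'(0)\zeta-g_\delta(\zeta),\,\tau\bigr),\qquad\tau\in\CC^{3k},
\end{align*}
converge uniformly on this ball to the corresponding maps defined by $g$. By Cauchy's estimate, their derivatives converge on a smaller ball. The limit has value $R(0,\tau)$ and derivative zero at the origin.

Thus, for small $\delta$ and $\tau$, the map $\Psi_{\delta,\tau}$ is a contraction of a small ball. Its fixed point solves \eqref{discrete}, satisfies $\eta(p_i)=\tau_i$, and depends holomorphically on $\tau$. It tends to zero with $(\delta,\tau)$. We obtain holomorphic maps $\widehat v_\tau$ satisfying (i).

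\smallskip
\noindent\emph{Step 3: positivity.}
For general $\tau$, each $\epsilon_j$ is either nonzero or identically zero nearby. The maps $\widehat v_\tau$ then form a holomorphic family. Differentiating in $\tau$ shows that sections of $\widehat v^*\Theta_V$ take arbitrary values at $p_1,\dots,p_k$. A quotient bundle of rank $q$ is therefore generically generated by sections vanishing at $k-1$ of these points, and has degree at least $q(k-1)$.

In particular, $c_1\cdot u+4n\geq3(k-1)$, which gives (ii). For $k$ large, Serre duality also gives $H^1(\widehat v^*\Theta_V(-p-q))=0$ for all $p,q$. The space of holomorphic maps $B\to V$ is then smooth at $\widehat v$, and the evaluation maps on pairs of points and on one-jets are submersions. Since $\dim V=3$, a general nearby map is an embedding missing the given curve. Its normal bundle is a quotient of the pullback of $\Theta_V$, which proves (iii).
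\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removing the obstructions}\label{unobstructed}

\subsection{Detecting obstructions on lines}
Let $Z$ be the twistor space of a compact connected anti-self-dual manifold. A fiber $R$ and a section $s\in H^0(R,K_Z^{-1})=H^0(\cO(4))$ define a functional $\alpha\mapsto\int_Rs\,\alpha$ on $H^1(Z,\Omega^1_Z\otimes K_Z)$. Denote it by $o(R,s)\in H^2(Z,\Theta_Z)$. The next lemma is an instance of the injectivity of the Penrose transform.

\begin{lemma}\label{penrose}
The classes $o(R,s)$, for fibers $R$ over any nonempty open subset of the base, span $H^2(Z,\Theta_Z)$.
\end{lemma}

\begin{proof}
Put $\cE=\Omega^1_Z\otimes K_Z$, and suppose that $\alpha\in H^1(Z,\cE)$ is annihilated by these classes. Let $\mathcal M$ be a connected neighborhood of the fibers in the space of lines. The fibers form a maximal totally real submanifold of $\mathcal M$. Let $\nu:\cF\to\mathcal M$ be the universal line and $\mu:\cF\to Z$ the evaluation map, which is a submersion. Consider the sequence
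\begin{align*}
0\longrightarrow\cN^*\otimes\mu^*K_Z\longrightarrow\mu^*\cE\longrightarrow\Omega^1_\nu\otimes\mu^*K_Z\longrightarrow0,
\end{align*}
where $\cN$ restricts to the normal bundle of each line. The image of $\alpha$ is a holomorphic section of the vector bundle $R^1\nu_*(\Omega^1_\nu\otimes\mu^*K_Z)$. It vanishes on an open set of fibers, and therefore identically. Over a ball in $\mathcal M$, the class $\mu^*\alpha$ thus comes from a class $\gamma\in H^1(\cN^*\otimes\mu^*K_Z)$.

Differentiation along the fibers of $\mu$, followed by projection, gives an operator
\begin{align*}
D:\mu^*\cE\longrightarrow\Omega^1_\mu\otimes\Omega^1_\nu\otimes\mu^*K_Z
\end{align*}
which annihilates $\mu^*\alpha$. Its restriction to $\cN^*\otimes\mu^*K_Z$ is $\cO$-linear. Up to twist, this restriction is dual to the map sending a normal section which vanishes at a point to its derivative there. For $\cO(1)^{\oplus2}$ that map is an isomorphism. Hence $\gamma=0$, and $\mu^*\alpha$ vanishes over every ball.

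View $\alpha$ as an affine bundle modelled on $\cE$. On a line, $\cE\simeq\cO(-6)\oplus\cO(-5)^{\oplus2}$, so the sections of the pulled-back affine bundle over these balls are unique. They patch to a section over $\cF$. Its derivative along $\mu$ lies in $\Omega^1_\mu\otimes\mu^*\cE$. This derivative vanishes, because $\Omega^1_\mu\simeq\cO(1)^{\oplus2}$ on each line. The section is therefore locally pulled back from $Z$. The twistor fibration gives a continuous section of $\mu$, along which we obtain a global holomorphic section of the affine bundle. Thus $\alpha=0$.
\end{proof}

\subsection{An unobstructed model}
Fix $N,Y,\ell$ as in Theorem~\ref{t:main}. Surgery on a null-homotopic two-sphere adds a summand $S^3\times S^3$. By Theorem~\ref{wall}, we may therefore assume that $b_3(Y)=0$. Put
\begin{align*}
M_0=Z(N)\#_\ell Y,\qquad A=H_2(Y),\qquad c=c_1(Y),\qquad \pi=\pi_1(N).
\end{align*}
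Let $Z^\circ$ be the complement of a tubular neighborhood of a fiber in $Z(N)$.

A \emph{model} is an almost complex manifold $X_i=Z(N)\#_\ell Y_i$, where $Y_i$ is tame and has a marking $h:H_2(Y_i)\to A$ with $h(\ell)=\ell$. Write $Y_i^\circ$ for the interior of the complement of $Z^\circ$. Let $\widetilde X_i$ be the covering defined by $\pi*\pi_1(Y_i)\to\pi$. By Mayer--Vietoris, $h$ and the identity of $Z^\circ$ induce a homomorphism
\begin{align*}
\widetilde h:H_2(\widetilde X_i)\longrightarrow H_2(\widetilde M_0)=\pi_2(M_0).
\end{align*}

\begin{proposition}\label{model}
For every sufficiently large $r$, there is a model $X_1$ which is a complex manifold and has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $H^2(X_1,\Theta_{X_1})=0$ and $\Td(Y_1)=\Td(Y)$. The marking $h$ is surjective, and $\pi_1(Y_1)$ is free on generators $\lambda_1,\dots,\lambda_r$.
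\item There are supplies $(U,\cL)$ in $X_1$ and $(U',\cL')$ in $Y_1^\circ$, the second contained in the first. Their lines are homotopic to $\ell$ in $X_1$ and $Y_1^\circ$, respectively. We call a map into $Y_1^\circ$ \emph{inner} if it is admissible for the second supply.
\item Every class in $H_2(Y_1)$ is represented by an inner sphere. For each $j$, it is also represented by an inner torus carrying a primitive loop freely homotopic to $\lambda_j$.
\item Every element of $\pi_2(M_0)$ is the image under $\widetilde h$ of a lift of an admissible sphere.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $a$ by
\begin{align*}
\tfrac12\bigl(\chi(N)+\operatorname{sign}(N)\bigr)+a-r=\Td(M_0).
\end{align*}
Then $a\geq0$ for large $r$. By Taubes's theorem, $N\#a\PP^2\#k\overline{\PP}{}^2$ is anti-self-dual for some $k$. Its twistor space $Z$ has Todd genus $(\chi+\operatorname{sign})/2$, by \cite{Hitchin}, and this equals $\Td(M_0)+r$. We have $Z=Z(N)\#_\ell Y_0$, where $Y_0$ is an $S^2$-bundle over $a\PP^2\#k\overline{\PP}{}^2$. The manifold $Y_0$ is simply connected and tame, and $\ell$ is primitive in $H_2(Y_0)$. All the following curves are chosen in $Y_0^\circ$.

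By Lemma~\ref{penrose}, there are distinct fibers $R_i$ and sections $s_i$ with simple zeros such that the classes $o(R_i,s_i)$ form two disjoint spanning collections for $H^2(Z,\Theta_Z)$. Take at least $\operatorname{rank}A$ fibers. Through each of the four zeros of $s_i$ choose a general line, and blow up these lines. By Lemma~\ref{modify}, the strict transform $\widetilde R_i$ is a $(-1,-1)$-curve. A trivializing section of the anticanonical bundle along $\widetilde R_i$ maps to a nonzero multiple of $s_i$. Under \eqref{H2}, the class $o(\widetilde R_i)$ therefore corresponds to $o(R_i,s_i)$.

Next choose further fibers $\ell_1,\dots,\ell_r$. Apply Proposition~\ref{comb} to constant maps to obtain $r$ rational curves $C$ with $c_1\cdot C>4$ and $H^1(\cN_C(-2))=0$, disjoint from each other and from all earlier curves. Blow up $c_1\cdot C-4$ general lines meeting each $C$. Lemma~\ref{modify}, applied to $\cN_C(-2)$, shows that the strict transforms $\ell_1',\dots,\ell_r'$ are lines.

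Apply Proposition~\ref{smoothing} to the $\widetilde R_i$ and the pairs $\ell_j,\ell_j'$. Let $X_1$ be a smooth fiber, with the parameter $t$ to be taken small. Each relation in Lemma~\ref{homology} equates a class of $H_2(Y_0)$ with a sum of exceptional fibers $f$, and each $f$ occurs in exactly one relation. Thus $Y_1$ is tame, with free fundamental group of rank $r$. The group $H_2(Y_1)$ has a basis containing $\ell$ and at least $\operatorname{rank}A$ classes with $c_1=1$. Since $A$ has a basis in $c^{-1}(1)$, there is a surjective marking with $h(\ell)=\ell$. This proves (i).

Let $\Xi\subset Z$ be the union of all the chosen curves. Take large connected open sets $U\Subset Z\setminus\Xi$ and $U'\Subset Y_0^\circ\setminus\Xi$, with $Z^\circ\cup U'\subset U$. They are covered by compact families of lines missing $\Xi$, and for $U'$ these lines can be taken in $Y_0^\circ$. The families persist for small $t$. This proves (ii).

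The classes in $H_2(Y_1)$ represented by inner spheres are closed under addition. For $U'$ large, they include all of $H_2(Y_0)$. They include each $\ell-f$, since the strict transform of a general line meeting the corresponding center has normal bundle $\cO(1)\oplus\cO$ and persists. Hence they include each $-f$. The relations then show that they include each $f$, and so all of $H_2(Y_1)$.

Near a general point of $Q_j$, the smoothing has coordinates $(x,y,z_1,z_2)$ with $xy=t$. The equations $z_1=z_2=0$ define a holomorphic annulus crossing the $j$-th neck. As $t\to0$, its boundary circles converge to circles in the simply connected set $Y_0^\circ\setminus\Xi$. Join these by a smooth annulus, and choose $U'$ large enough to contain it. For small $t$, the two annuli form an inner torus carrying $\lambda_j$. Adding inner spheres changes its class arbitrarily. This proves (iii).

Finally, $H_2(\widetilde M_0)$ is generated by lifts of spheres in $Z^\circ$ and by the translates of $A$. Since $\pi_1(U)\to\pi$ is onto, connected sums along paths in $U$ give (iv).
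\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{t:main}}\label{proof}

Let $\Sigma_1,\dots,\Sigma_q\subset M_0$ be the spheres on which surgery is to be done. By Lemma~\ref{generate}, we can choose a finite list of triples
\begin{align*}
(\beta_j,\psi_j,e_j),\qquad c(\beta_j)=c(\psi_j)=1,\quad e_j\in\{0,2\},\quad 1\leq j\leq d,
\end{align*}
such that every element of $\cP$ is a combination, with \emph{nonnegative} integer coefficients, of the polynomials
\begin{align}\label{generators}
(1-e_j)\,G(\beta_j,\psi_j).
\end{align}
Repeating triples if necessary, we may apply Proposition~\ref{model} with $r=3d$. Notice that $d$ is fixed before Taubes's theorem is used.

\subsection{The handles}
Choose $\varphi_1,\dots,\varphi_4\in c^{-1}(1)$ with sum $\ell$. Extend $h$ to
\begin{align*}
\Lambda=H_2(Y_1)\oplus\ZZ\phi_1\oplus\dots\oplus\ZZ\phi_4
\end{align*}
by $h(\phi_a)=\varphi_a$. The element $\rho=\ell-\sum\phi_a$ is primitive and lies in the kernel. Complete it to a basis of the kernel by elements
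\begin{align*}
\kappa_i=\alpha_i-\sum_am_{ia}\phi_a,\qquad \alpha_i\in H_2(Y_1).
\end{align*}
Using Proposition~\ref{model}, choose the following maps, which we call \emph{handles}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item An inner sphere in each class $\alpha_i$.
\item For each $\Sigma_i$, an admissible sphere with a lift mapping to $[\Sigma_i]$ under $\widetilde h$.
\item For each $j$, three inner tori whose classes map under $h$ to $\beta_j-\ell$, $2\beta_j-\ell$, and $\beta_j+\psi_j-\ell$. The $3d$ tori carry the $3d$ loops $\lambda_1,\dots,\lambda_r$, one each.
\end{enumerate}

Choose a general line $R\in\cL'$ meeting $U'$, and general lines of $\cL'$ through four points of $R\cap U'$. Choose $d$ further general lines of $\cL'$ meeting $U'$. All these lines miss the handles. Blow up all of them except $R$.

The first four give divisors $D_1,\dots,D_4$, whose fiber classes we identify with $\phi_1,\dots,\phi_4$. The strict transform $\widetilde R$ is a $(-1,-1)$-curve of class $\rho$. The others give quadrics $E_1,\dots,E_d$, with fiber classes $f_1,\dots,f_d$. Remove the blown-up lines from both supplies, so that the lines of the supplies miss these divisors.

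To each of the three tori with index $j$, add the strict transform of a general line of the original $\cL'$ meeting the center of $E_j$. The tori remain inner. Each now meets $E_j$ at one point, near which it is holomorphic and transverse, and its class has changed by $\ell-f_j$.

For $a=1,\dots,4$, let $T_a$ be the strict transform of a general line of the original $\cL'$ meeting the center of $D_a$. Its normal bundle is $\cO(1)\oplus\cO$, and it meets $D_a$ transversely at one point. Choose a small holomorphic disk $\Delta_a\subset U'$ meeting $T_a$ at one point, in a general direction. Add to every handle a null-homotopic sphere in $U'$ which contains the four disks, parametrized holomorphically.

Now apply Proposition~\ref{comb} to each handle, using the second supply for types (a) and (c). Take $B_0$ disjoint from the four disks and from the preimage of the $E_j$. We obtain disjoint smooth curves $C$, all missing $\widetilde R$. Each has a large number $n=n(C)$ of teeth and contains a disk close to each $\Delta_a$. The rational curves miss the $E_j$. The three elliptic curves with index $j$ miss the other quadrics and meet $E_j$ transversely, at single points $x_{j0},x_{j1},x_{j2}$. After a small deformation, no two of these points lie on a ruling.

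\subsection{The conifold transitions}
We next lower the degrees of the normal bundles. Each blow-up used for this purpose will come with a $(-1,-1)$-curve which cancels the class it adds.

Fix one of the curves $C$. Some curve near $T_a$ meets the disk of $C$ near $\Delta_a$. In the blow-up of that disk, its strict transform has trivial normal bundle, so its deformations foliate a neighborhood. The leaves are transverse to $\PP(\cN_C)$ and to $D_a$. Thus there is a family of curves $T$ near $T_a$, parametrized by an open subset of $\PP(\cN_C)$, such that each $T$ meets $C$ in the prescribed point and direction. The points $T\cap D_a$ fill an open subset of $D_a$. A general $T$ meets $C$ only once. Apart from that point, neither $T$ nor the fiber $F$ of $D_a$ through $T\cap D_a$ meets any previously chosen curve.

Blow up such a curve $T$, and let $f_T$ be the new fiber class. The normal bundle of $F$ is $\cO\oplus\cO(-1)$, and its nonzero sections are tangent to $D_a$. Since $T$ is transverse to $D_a$, the strict transform $\widetilde F$ is a $(-1,-1)$-curve. Its class is $\phi_a-f_T$.

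For the curve of type (a) with index $i$, do this with $n+m_{ia}$ curves near $T_a$, for each $a$. For a curve of type (b) or (c), use $n$ curves near each $T_a$. In the rational cases the total is $c_1\cdot C$, so the strict transform is a $(-1,-1)$-curve by Lemma~\ref{modify}.

Denote the strict transforms of the elliptic curves by $\Gamma_{j0},\Gamma_{j1},\Gamma_{j2}$. Their normal bundles have degrees $0,1,1$. Let $\sigma_j$ be the ruling of $E_j$ other than $f_j$. Put $\mathcal V_{j0}=\cN_{\Gamma_{j0}}$. Let $\mathcal V_{j1}$ be the modification of $\cN_{\Gamma_{j1}}$ at $x_{j1}$ in the direction $f_j$, and $\mathcal V_{j2}$ the modification of $\cN_{\Gamma_{j2}}$ at $x_{j2}$ in the direction $\sigma_j$. By Proposition~\ref{comb}(iii), we may apply Lemma~\ref{modify} after making these modifications. A general choice of the curves $T$ therefore gives
\begin{align}\label{acyclic}
H^0(\mathcal V_{jk})=H^1(\mathcal V_{jk})=0,\qquad k=0,1,2.
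\end{align}

By \eqref{H2}, the resulting threefold still has $H^2(\Theta)=0$. Use Proposition~\ref{smoothing} to contract and smooth $\widetilde R$, all the $\widetilde F$, and all the curves of types (a) and (b). Call the result $X_2$. The quadrics $E_j$ and the curves $\Gamma_{jk}$ miss the nodes, and their normal bundles have vanishing $H^1$. For a small smoothing they persist, together with their intersection pattern and \eqref{acyclic}. We keep the same notation for them.

Let $\widehat X_2$ be the smooth manifold obtained by omitting the surgeries of type (b). All the other operations took place in $Y_1^\circ$, so $\widehat X_2=Z(N)\#_\ell Y_2$. The surgeries on the $\widetilde F$ identify each $f_T$ with the corresponding $\phi_a$. Those on $\widetilde R$ and the curves of type (a) then kill $\rho$ and the classes $\kappa_i+n\rho$, which form a basis of $\ker(h|_\Lambda)$. By Lemma~\ref{homology}, $Y_2$ is tame, $\pi_1(Y_2)=\pi_1(Y_1)$, and
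\begin{align}\label{Y2}
H_2(Y_2)=A\oplus\ZZ f_1\oplus\dots\oplus\ZZ f_d.
\end{align}
In this decomposition,
\begin{align}\label{Gamma}
\Gamma_{j0}=\beta_j-f_j,\qquad \Gamma_{j1}=2\beta_j-f_j,\qquad\Gamma_{j2}=\beta_j+\psi_j-f_j.
\end{align}
We also have $\Td(Y_2)=\Td(Y)$.

The curves of type (b) give disjoint spheres $\widehat\Sigma_i\subset\widehat X_2$, which miss the $E_j$ and $\Gamma_{jk}$. Surgery on them recovers $X_2$. In the covering with group $\pi$, the four disks on a lift of such a sphere lie in one copy of $Y_1^\circ$. The teeth and the blow-ups therefore change the image of its class in $\pi_2(M_0)$ by $n\ell-n\sum\varphi_a=0$. Thus this image is still $[\Sigma_i]$.

\subsection{Correcting the characteristic classes}
No further deformations will be made. Choose integers $s_1,\dots,s_d\geq2$. Fix $j$ and omit it from the notation.

On $E\simeq\PP^1\times\PP^1$, choose a smooth rational curve $C_1\in|f+e\sigma|$, independent of $s$, which is tangent to the ruling $f$ at $x_1$ and misses $x_0,x_2$. For $e=0$ this is the ruling through $x_1$, and for $e=2$ it is the graph of a quadratic map ramified at $x_1$. Choose $C_2\in|\sigma+sf|$ to be the graph of a map of degree $s$ which is tangent to the ruling $\sigma$ at $x_2$ and misses $x_0,x_1$.

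Blow up $C_1$, and then the strict transform $\widetilde C_2$. Let $f',f''$ be the two new fiber classes. Since $C_1\cdot C_2=1+es$ on $E$,
\begin{align}\label{C2}
\widetilde C_2=\sigma-f'+s\,(f-ef').
\end{align}
The strict transforms of $\Gamma_0,\Gamma_1,\Gamma_2$ have normal bundles $\mathcal V_0,\mathcal V_1,\mathcal V_2$, which are flat by \eqref{acyclic}. By \eqref{Gamma}, their classes are
\begin{align}\label{lastrelations}
\beta-f,\qquad 2\beta-f-f',\qquad\beta+\psi-f-f''.
\end{align}

Do this for every $j$. Then apply Theorem~\ref{hopf} to all $3d$ elliptic curves, using the loops $\lambda_1,\dots,\lambda_r$. We obtain a compact complex threefold $X_3$. The same operations turn $\widehat X_2$ into $\widehat X_3=Z(N)\#_\ell Y_3$.

By Lemma~\ref{homology}, $Y_3$ is simply connected and tame. Dividing by the classes \eqref{lastrelations} sets $f=f'=\beta$ and $f''=\psi$. Hence \eqref{Y2} gives an isomorphism $h_3:H_2(Y_3)\to A$, which is a marking with $h_3(\ell)=\ell$.

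Let $P_s$ be its index polynomial, where $s=(s_1,\dots,s_d)$. By Lemma~\ref{homology}(iv), we may compute $P_s$ before the Hopf transformations. In \eqref{C2}, the coefficient of $s$ maps to $(1-e)\beta\in A$. Formula \eqref{blowindex} therefore gives
\begin{align*}
P_s=P_{(2,\dots,2)}+\sum_{j=1}^d(s_j-2)(1-e_j)\,G(\beta_j,\psi_j).
\end{align*}
Both $P_{Y,\mathrm{id}}$ and $P_{(2,\dots,2)}$ take the value $\Td(Y)$ at the origin, so their difference belongs to $\cP$. By the choice of \eqref{generators}, there are $s_j\geq2$ with $P_s=P_{Y,\mathrm{id}}$. Fix these values.

Then $h_3$ matches the cubic forms, $p_1$, and $c_1$, and hence also $w_2$. By Theorem~\ref{wall}, it is induced by a diffeomorphism $Y_3\to Y$. After an isotopy, this diffeomorphism identifies the framed neighborhoods of $\ell$. It extends by the identity of $Z^\circ$ to a diffeomorphism $\widehat X_3\to M_0$.

This map preserves the spin$^c$ structures on both pieces. It preserves them globally because $H^1(S^2\times S^3)=0$. It also carries each $\widehat\Sigma_i$ to a sphere homotopic to $\Sigma_i$, and hence to $\Sigma_i$ itself after a further isotopy. Performing surgery on both sides gives a diffeomorphism $X_3\to M$ which preserves the homotopy class of almost complex structures. This proves Theorem~\ref{t:main}. \qed

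%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{applications}

Give $S^2\times S^4$ the almost complex structure with $c_1=4$ on $\ell=S^2\times\{\mathrm{pt}\}$. Fiber sum with this manifold changes nothing.

\subsection{Proof of Theorem~\ref{t:twistor}}
To define the blow-up of $Z(N)$, homotope the almost complex structure near a fiber to that of $\cO(1)^{\oplus2}$. The blow-up is $Z(N)\#_\ell Y'$, where $Y'$ is the blow-up of $S^2\times S^4$ along a parallel copy of $\ell$. The class $c_1(Y')$ takes the value one on an exceptional fiber, so Theorem~\ref{t:main} applies.

For the second claim, $w_2(Y)\ne0$ has a primitive integral lift. Apply Theorem~\ref{t:main} to $(S^2\times S^4)\#Y$. \qed

\subsection{Cancelling a fiber summand}
\begin{lemma}\label{cancel}
Let $M$ be a closed almost complex six-manifold containing spheres $\ell$ and $\Sigma$ with $c_1\cdot\ell=4$ and $c_1\cdot\Sigma=1$. Let $Y_1$ be simply connected, tame, and almost complex, with a sphere $\ell$ of primitive class and $c_1\cdot\ell=4$. There is a simply connected tame almost complex manifold $Y'$, containing spheres with $c_1=4$ and $c_1=1$, such that $M$ is obtained from $M\#_\ell Y_1\#_\ell Y'$ by surgeries on spheres with $c_1=0$.
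\end{lemma}

\begin{proof}
Let $S$ be the nontrivial linear $S^4$-bundle over $S^2$, with $c_1=1$ on a section $\phi$. Let $-Y_1$ be $Y_1$ with the opposite orientation and the same class $c_1$. Put $Y'=(-Y_1)\#S$.

Choose a marking $H_2(Y_1)\to\ZZ\ell\oplus\ZZ\phi$ fixing $\ell$, and use the same map on $-Y_1$. Together with the inclusion of $H_2(S)=\ZZ\phi$, these give a surjective marking of the tame manifold $Y_1\#_\ell Y'$. Its index polynomial is zero, since the contributions of $Y_1$ and $-Y_1$ cancel and $S$ bounds a disk bundle. Perform surgery on a basis of the kernel. This preserves the index polynomial, by cobordism invariance. By Lemma~\ref{homology} and Theorem~\ref{wall}, the result is $(S^2\times S^4)\#S$, with the same classes $\ell$ and $\phi$. Thus $M\#_\ell Y_1\#_\ell Y'$ has been changed into $M\#S$.

Now $M\#S$ is obtained from $M$ by attaching a two-handle, whose belt sphere is a fiber $S^4$. The connected sum of $\phi$ with $-\Sigma$ has $c_1=0$ and meets this belt sphere transversely once. Surgery on it cancels the handle and gives $M$. By general position, all the surgeries can be done simultaneously.
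\end{proof}

\subsection{Proof of Theorem~\ref{t:bundles}}
Write $M$ as the sphere bundle of an oriented rank-three bundle $V$, so that $w=w_2(N)+w_2(V)$. Represent the Poincar\'e dual of $w$ by a generically immersed sphere. Resolve its double points by connected sums with $\PP^2$ or $\overline{\PP}{}^2$. Use further such sums to make its self-intersection number one. We obtain
\begin{align*}
N'=N\#W\cong N_0\#\PP^2,
\end{align*}
where $W$ is simply connected and the class $w'$ dual to the line in $\PP^2$ restricts to $w$ on punctured $N$.

Extend $V$ from punctured $N$ to a bundle $V'$ on $N'$ with $w_2(V')=w_2(N')+w'$, and let $M'$ be its sphere bundle. Oriented rank-three bundles over a three-complex are determined by $w_2$ \cite{DW}. Over punctured $N_0$, the bundle $V'$ is therefore isomorphic to $\Lambda^+$. Consequently,
\begin{align*}
M\#_\ell Y_1\cong M'\cong Z(N_0)\#_\ell Y_2,
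\end{align*}
where $Y_1$ and $Y_2$ are $S^2$-bundles over $W$ and $\PP^2$, and $\ell$ is a fiber throughout. Both $Y_1$ and $Y_2$ are simply connected and tame, with $\ell$ primitive.

Choose an almost complex structure on $Y_2$ with $c_1\cdot\ell=4$. It induces structures on $M'$, and hence on $M$ and $Y_1$. Since $\pi_2(M)\to\pi_2(N)$ is onto, the hypothesis on $w$ gives a sphere in $M$ on which $c_1$ is odd. Combining it with $\ell$, we obtain a sphere with $c_1=1$. By Lemma~\ref{cancel}, $M$ is obtained by surgeries from $Z(N_0)\#_\ell(Y_2\#_\ell Y')$. Theorem~\ref{t:main} now gives a complex structure on $M$.

For (i), choose a spherical class on which $w_2(N)$ is nonzero, and let $w$ be its Poincar\'e dual modulo two. The class has odd square, so $w$ satisfies both hypotheses. There are infinitely many bundles $V$ with $w_2(V)=w_2(N)+w$, distinguished by $p_1(V)$ \cite{DW}.

For (ii), take $w=w_2(N)$ and put $\pi=\pi_1(N)$. If $x\in H^2(N,\ZZ/2)$ is pulled back from $B\pi$, then $w\cdot x=x^2=0$, because the fundamental class of $N$ maps to zero in $H_4(\pi)$. The Poincar\'e dual of $w$ thus maps to zero in $H_2(\pi,\ZZ/2)$. By the Hopf exact sequence, it is spherical.

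For (iii), the class $w_2(N\#\PP^2)$ is dual to a line in $\PP^2$ and is nonzero on that line. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Questions}\label{questions}

\begin{enumerate}
\item \emph{The spin case.} Does every twistor space $Z(N)$ admit a complex structure? Our blow-ups create spheres with $c_1=1$, and surgery along curves cannot remove them. For the same reason, we obtain nothing on Calabi's problem \cite{Calabi} for the product of $S^4$ with a surface of genus at least two.

\item \emph{The remaining sphere bundles.} Can one drop the assumption in Theorem~\ref{t:bundles} that $w$ is dual to a spherical class? This would give a complex structure on $N\times S^2$ whenever the universal cover of $N$ is not spin.

\item \emph{Surgery on three-spheres.} Our argument avoids creating unwanted third homology because it has no way to remove it. Is there a holomorphic surgery, available on threefolds covered by lines, which kills a prescribed class in $H_3$?
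\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F. Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. \textbf{85} (1957), 181--207.

\bibitem{AHS} M.~F. Atiyah, N.~J. Hitchin, and I.~M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A \textbf{362} (1978), 425--461.

\bibitem{Calabi} E. Calabi, \emph{Construction and properties of some $6$-dimensional almost complex manifolds}, Trans. Amer. Math. Soc. \textbf{87} (1958), 407--438.

\bibitem{AC} Claude and L. Alp\"oge, \emph{The $(3,4,\infty)$ modular family of $2$-tori, completed at its three special points, is a complex structure on $S^6$}, Preprint, \url{https://alpo.ge/s6.pdf}, 2026.

\bibitem{Clemens} C.~H. Clemens, \emph{Double solids}, Adv. Math. \textbf{47} (1983), 107--230.

\bibitem{Deschamps} G. Deschamps, \emph{Compatible complex structures on twistor spaces}, arXiv:0810.1135.

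\bibitem{DW} A. Dold and H. Whitney, \emph{Classification of oriented sphere bundles over a $4$-complex}, Ann. of Math. (2) \textbf{69} (1959), 667--677.

\bibitem{Donaldson} S.~K. Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. \textbf{3} (1993), 179--200.

\bibitem{DF} S.~K. Donaldson and R. Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity \textbf{2} (1989), 197--239.

\bibitem{Engel} P. Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442, 2026.

\bibitem{Friedman} R. Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986), 671--689.

\bibitem{GTY} M. Gao, Z. Tang, and W. Yan, \emph{A complex structure on $T^2\times S^4$: the genus-one case of Calabi's problem}, arXiv:2610.06067, 2026.

\bibitem{Gournay} A. Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. \textbf{22} (2012), 311--351.

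\bibitem{GHS} T. Graber, J. Harris, and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{GFL} S. Guo, E.~X. Fang, and J. Lu, \emph{A complex structure on $S^2\times S^4$}, arXiv:2609.05504, 2026.

\bibitem{Hitchin} N.~J. Hitchin, \emph{K\"ahlerian twistor spaces}, Proc. London Math. Soc. (3) \textbf{43} (1981), 133--150.

\bibitem{HW} W. Hu and P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264, 2026.

\bibitem{Jupp} P.~E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. \textbf{73} (1973), 293--300.

\bibitem{Kato} M. Kato, \emph{On compact complex $3$-folds with lines}, Japan. J. Math. (N.S.) \textbf{11} (1985), 1--58.

\bibitem{Kodaira} K. Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. \textbf{85} (1963), 79--94.

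\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer-Verlag, Berlin, 1996.

\bibitem{LeBrun} C. LeBrun, \emph{Topology versus Chern numbers for complex $3$-folds}, Pacific J. Math. \textbf{191} (1999), 123--131.

\bibitem{LLZ} R. Liang, C. Liu, and Y. Zhang, \emph{Remarks on the complex structures on $\PP^3$ and $S^2\times S^4$}, arXiv:2608.29651, 2026.

\bibitem{Taubes} C.~H. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. \textbf{36} (1992), 163--253.

\bibitem{Tsuji} H. Tsuji, \emph{Complex structures on $S^3\times S^3$}, Tohoku Math. J. (2) \textbf{36} (1984), 351--376.

\bibitem{Combs} J. Viaclovsky, \emph{Combs and complex structures on the six-sphere}, arXiv:2610.10451, 2026.

\bibitem{K3} J. Viaclovsky, \emph{K3 surfaces and the six-sphere}, arXiv:2612.35660, 2026.

\bibitem{Wall} C.~T.~C. Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. \textbf{1} (1966), 355--374.

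\bibitem{Yau} S.-T. Yau, \emph{Review of geometry and analysis}, Asian J. Math. \textbf{4} (2000), 235--278.

\bibitem{Zhubr} A.~V. Zhubr, \emph{Closed simply connected six-dimensional manifolds: proofs of classification theorems}, St. Petersburg Math. J. \textbf{12} (2001), 605--680.

\end{thebibliography}
\end{document}
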